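\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defa}{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\Cx}{\mathcal C}
\newcommand{\s}{\lfloor s\rfloor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cp}{cp}
\DeclareMathOperator{\dom}{dom}

\title{Fast Fourier Transforms for All Finite Groups\\ of Bounded Field Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is conjectured that every finite group $G$ has a Fourier transform computable in $O(|G|\log^c|G|)$ operations. We prove the bound $O(|G|(\log|G|)^{c\log q})$ for every finite group, where $q\geq 2$ bounds the sizes of the fields of its composition factors of Lie type. This gives quasilinear transforms for the symplectic, orthogonal and unitary groups over any fixed field, and for all groups built by extensions from linear groups over that field, these groups, and cyclic, alternating and sporadic groups. We also show that the corresponding conjecture for inverse semigroups, in the semigroup basis, is false: the worst-case exponent is exactly $3/2$.
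\end{abstract}

\section{Introduction}

A Fourier transform on a finite group $G$ takes a function $f:G\to\C$ to the matrices
\[
\hat f(\rho)=\sum_{g\in G}f(g)\rho(g),
\]
one for each irreducible representation $\rho$. The usual way to compute it is to transform $f$ on each coset of a subgroup $H$ and then combine the results, and combining them one coset at a time costs at least $[G:H]$ operations per output. For example, $S_n$ has a subgroup of index $n$, which is less than $\log|S_n|$ for large $n$. The symplectic group $Sp_{2n}(2)$, on the other hand, has order about $2^{2n^2+n}$, and its smallest index is about $2^{2n-1}$. Here the method loses a factor exponential in $\sqrt{\log|G|}$.

The central conjecture of the subject is that such losses can always be avoided: there should be absolute constants $c_1,c_2$ such that every finite group has a fast Fourier transform (FFT) with at most $c_1|G|\log^{c_2}|G|$ operations \cite{MRNotices,Rook}. Bounds of this form were obtained for abelian groups \cite{Bluestein}, for symmetric groups by Clausen \cite{Clausen} and Maslen \cite{Maslen}, and for supersolvable groups by Baum \cite{Baum}. For classical groups of rank $n$ over $\F_q$, separation of variables gives $q^{O(n)}|G|$ \cite{MRSep,MRW}. For general groups, Umans \cite{Umans} proved the bound $O(|G|^{\omega/2+\epsilon})$, in arbitrary bases, where $\omega$ is the exponent of matrix multiplication. It is now known that $\omega\leq 9/4$ \cite{OpenAI}, and a matching lower bound has been announced \cite{OpenAILower}, so this approach appears to end at $|G|^{9/8+\epsilon}$.

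In this paper we prove a bound of the conjectured form for every finite group, with an exponent $c_2$ that depends only on the largest field over which a composition factor of Lie type is defined. The ranks of these factors, the primes dividing $|G|$, and the extensions are all unrestricted. We do not prove the full conjecture, since our exponent grows like the logarithm of the field size.

The proof has two parts. We first show that the Fourier transform on any group is a product of $O(\log^3|G|)$ block-diagonal matrices. Each block is a cyclic Fourier transform or has size at most the largest minimal permutation degree of a nonabelian composition factor. For $Sp_{2n}(2)$ these blocks are too large to apply directly, and we know nothing about their entries. However, a typical block of size $m$ must be applied to $m^{\Omega(\log m)}$ vectors at once. The second part of the proof shows that \emph{any} $m\times m$ matrix can be applied to that many vectors at polylogarithmic cost per entry.

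Malandro and Rockmore \cite{Rook} carried the problem from groups to inverse semigroups, beginning with the rook monoid $R_n$, and Malandro \cite{Malandro,MalandroInv} developed the general theory. An inverse semigroup algebra has two natural bases. In the groupoid basis our results for groups transfer at once. In the semigroup basis we determine the worst-case complexity up to a logarithm, and it is far from linear.

The paper proceeds as follows. Section \ref{Prelim} fixes the model of computation, states the main results, and collects the representation theory that we need. Section \ref{Bases} compares adapted bases for different subgroup chains, and Section \ref{FirstFFT} uses the comparison to factor the Fourier transform.

Section \ref{Batch} gives the algorithm for applying one matrix to many vectors. It can be read on its own. Section \ref{SecondFFT} joins the two parts and proves the main theorem. Section \ref{Semigroups} treats inverse semigroups.

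\section{Preliminaries}\label{Prelim}

Groups and semigroups are finite, modules are finite-dimensional complex left modules, and logarithms have base $2$. Every constant implied by $O$ or $\Omega$ in our statements and proofs is absolute.

\subsection{Computational complexity}

\begin{defa}[complexity]
An \emph{operation} computes $ay+z$, where $a\in\C$ is a precomputed constant and each of $y,z$ is an input, an earlier result, or $0$. We write $\Cx(G)$ for the least number of operations that computes all the $\hat f(\rho)$ from $f$, minimized over all complete sets of inequivalent irreducible matrix representations of $G$.
\end{defa}

This is the linear form of the measure used in \cite{Rook}. As usual, there is no charge for finding the representations or the constants. We use the fact that the Fourier transform on an abelian group $\Gamma$ and its inverse cost $O(|\Gamma|\log|\Gamma|)$ operations \cite{Bluestein,Baum}. Convolution on $\Gamma$ with a fixed function therefore has the same cost.

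\begin{defa}[three invariants]
The \emph{field size} $q(G)$ is the least integer $q\geq2$ such that every composition factor of $G$ is cyclic, alternating, sporadic, or of Lie type over a field with at most $q$ elements. (We count the Tits group as sporadic.) We let $\mu(G)$ be the least integer $\mu\geq 2$ such that every nonabelian composition factor embeds in $S_\mu$. We let $\nu(G)$ be the product of the orders of the nonabelian composition factors, with multiplicity.
\end{defa}

Our main result is the following.

\begin{thm}\label{Main}
There are absolute constants $c_1,c_2$ such that every finite group satisfies
\[
\Cx(G)\leq c_1|G|(\log|G|)^{c_2\log q(G)}.
\]
\end{thm}

It follows from two bounds in terms of $\mu$ and $\nu$. The first does not depend on the classification of finite simple groups.

\begin{thm}\label{MuThm}
For every finite group, $\Cx(G)=O\big((\mu(G)+\log|G|)\,|G|\log^3|G|\big)$. For every subgroup $G$ of $S_n$, $\Cx(G)=O(n^4|G|)$.
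\end{thm}

\begin{thm}\label{NuThm}
Let $G$ be nonsolvable, and put $\mu=\mu(G)$ and $h=\log\nu(G)/\log\mu$. Then
\[
\Cx(G)=O\big(\mu^{262\log(2h)/h}\,|G|\log^{11}|G|\big).
\]
\end{thm}

For an inverse semigroup $S$, let $\Cx^s(S)$ be defined like $\Cx(G)$, with $\hat f(\rho)=\sum_{s\in S}f(s)\rho(s)$.

\begin{thm}\label{SemiThm}
Every inverse semigroup satisfies $\Cx^s(S)=O(|S|^{3/2})$. There are arbitrarily large commutative inverse semigroups with $\Cx^s(S)=\Omega(|S|^{3/2}/\log|S|)$.
\end{thm}

Theorem \ref{MuThm} is proved in Section \ref{FirstFFT}, Theorems \ref{NuThm} and \ref{Main} in Section \ref{SecondFFT}, and Theorem \ref{SemiThm} in Section \ref{Semigroups}.

\subsection{Admissible chains}\label{Chains}

Fix an integer $\mu\geq2$.

\begin{defa}[admissible chain]
A subgroup $H\leq K$ is \emph{admissible} in $K$ if $[K:H]\leq\mu$ or $H$ is normal of prime index. A chain $K_0\geq K_1\geq\cdots\geq K_\ell=1$ is \emph{admissible}, of length $\ell$, if each $K_i$ is admissible in $K_{i-1}$.
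\end{defa}

Admissibility is preserved by conjugation. If $H$ is admissible in $K$, then $H\cap L$ is admissible in $K\cap L$ for every subgroup $L$ of an ambient group.

For $\mu=\mu(G)$, the group $G$ has an admissible chain of length at most $\log|G|$. Take a composition series, refine each nonabelian factor by successive point stabilizers in a faithful action on $\mu$ points, and delete repetitions. We call this a \emph{refined composition series}.

We need two standard facts about $H\leq K$, an irreducible $K$-module $\sigma$, and an irreducible $H$-module $\tau$.

\begin{enumerate}
\item[(F1)] The multiplicities $m_\rho$ of the irreducible modules $\rho$ in $\Ind_H^K\tau$ satisfy $\sum m_\rho^2\leq[K:H]$. Indeed, $\sum m_\rho d_\rho=[K:H]d_\tau$ and $d_\rho\geq m_\rho d_\tau$, where $d$ denotes dimension.
\item[(F2)] Let $H$ be normal of prime index $p$. If $\sigma|_H$ is reducible, it is the sum of $p$ nonisomorphic irreducible submodules, which any element of $K\setminus H$ permutes cyclically. If $\Ind_H^K\tau$ is reducible, it is the sum of $p$ nonisomorphic extensions of $\tau$, obtained from any one of them by tensoring with the characters of $K/H$. In particular, $\sigma|_H$ and $\Ind_H^K\tau$ are multiplicity-free. See \cite[Chapter 6]{Isaacs}.
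\end{enumerate}

\subsection{Adapted bases and layers}

\begin{defa}[adapted basis]
Let $K_0\geq\cdots\geq K_\ell$ be a chain and $V$ an irreducible $K_0$-module. Put $\Y_0=\{V\}$. A \emph{branching system} for $V$ consists of a complete set $\Y_i$ of nonisomorphic irreducible $K_i$-modules for each $i\geq1$, together with a basis of $\Hom_{K_i}(\tau,\sigma)$ for all $\tau\in\Y_i$ and $\sigma\in\Y_{i-1}$. These basis elements are the \emph{edges} at level $i$. A composite $e_1\cdots e_\ell$ of edges, one from each level, is a \emph{path}. The images of the paths decompose $V$ into irreducible $K_\ell$-modules. If $K_\ell=1$, we take $\Y_\ell=\{\C\}$ and call the vectors $e_1\cdots e_\ell(1)$ an \emph{adapted basis}.
\end{defa}

Replacing the members of $\Y_i$, for $0<i<\ell$, by isomorphic modules and transporting the edges does not change the adapted basis.

\begin{defa}[layer]
A \emph{layer} is an invertible matrix that becomes block diagonal after its rows and columns are permuted, where each block is of one of two kinds. A \emph{small block} is a square matrix of size at most $\mu$. A \emph{Fourier block} is $DF_pD'$, where $D,D'$ are monomial matrices, $p$ is a prime dividing the order of the ambient group, and $F_p$ is the Fourier matrix of $\Z/p\Z$. Two bases are \emph{$t$ layers apart} if their transition matrix is a product of at most $t$ layers.
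\end{defa}

Inverses and direct sums of layers are layers. If $p_{\max}$ is the largest prime dividing the group order, a layer can be applied with
\begin{equation}\label{LayerCost}
O(\mu+\log p_{\max})\ \text{ operations per coordinate.}
\end{equation}

\begin{lem}\label{Shift}
Let $Y$ be an invertible operator on a space of dimension $p$. Suppose that $Y$ permutes the lines spanned by the vectors of one basis in a single cycle, and that a second basis consists of eigenvectors of $Y$. Then the transition matrix is $DF_pD'$ with $D,D'$ monomial.
\end{lem}

\begin{proof}
Order and rescale the first basis so that $Yv_j=cv_{j+1}$ for all $j\in\Z/p\Z$. Then $Y$ has distinct eigenvalues, and its eigenvectors are the multiples of the vectors $\sum_j\zeta^{j}v_j$ with $\zeta^p=1$.
\end{proof}

\section{Changing from one adapted basis to another}\label{Bases}

\subsection{Two admissible subgroups}

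In this subsection $A$ and $B$ are admissible in $K$. Given a decomposition $V=\bigoplus V_i$, we call a basis of $\Hom(\tau,V)$ \emph{subordinate} to it if the basis is a union of bases of the spaces $\Hom(\tau,V_i)$.

\begin{lem}[restriction]\label{ResSquare}
Let $C=A\cap B$, let $\sigma$ be an irreducible $K$-module, and let $\tau$ be an irreducible $C$-module. Take two bases of $X=\Hom_C(\tau,\sigma)$, subordinate to decompositions of $\sigma$ into irreducible $A$-modules and into irreducible $B$-modules, respectively. Then they are one layer apart.
\end{lem}

\begin{proof}
There is nothing to prove if $\dim X\leq\mu$. This holds by (F1) if both subgroups have index at most $\mu$, since then $[K:C]\leq\mu^2$. Suppose that $A$ is normal of prime index and $[K:B]\leq\mu$. Then $\sigma|_A$ is multiplicity-free, and $\Ind_C^A\tau$ has at most $[A:C]\leq\mu$ irreducible summands. Frobenius reciprocity again gives $\dim X\leq\mu$. The same holds with $A$ and $B$ exchanged.

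So assume that both are normal of prime index and that $\dim X>1$. By (F2), $A\neq B$, and hence $C$ is normal of prime index in both $A$ and $B$. Thus $\dim\Hom_C(\tau,W)\leq1$ for every irreducible $A$-module or $B$-module $W$. It follows that $\sigma|_A$ is reducible, with $p=[K:A]$ summands. It also follows that two nonisomorphic summands of $\sigma|_B$ contain $\tau$. Hence $\Ind_C^B\tau$ is reducible, and we may extend $\tau$ to $B$.

Choose $b\in B\setminus A$ and define $Y$ on $X$ by $Yf=bfb^{-1}$. It maps $\Hom_C(\tau,W)$ onto $\Hom_C(\tau,bW)$. Since $b$ permutes the $p$ summands of $\sigma|_A$ cyclically, $\dim X=p$ and $Y$ permutes the lines of the first basis cyclically. Since $b$ preserves each summand of $\sigma|_B$, the second basis consists of eigenvectors. Apply Lemma \ref{Shift}.
\end{proof}

Now let $\tau$ be an irreducible $B$-module, and write $V=\Ind_B^K\tau$ as the direct sum of its \emph{fibers} $g\tau$, for $g\in K/B$. If $W\subseteq g\tau$ is an irreducible submodule for $A\cap gBg^{-1}$, then the span $AW$ of its $A$-translates is the $A$-module induced from $W$. A direct sum decomposition of $V$ into modules $AW$ of this kind will be called a \emph{Mackey decomposition}.

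\begin{lem}[induction]\label{IndSquare}
Let $\eta$ be an irreducible $A$-module. Take two bases of $X=\Hom_A(\eta,V)$, subordinate to a decomposition of $V$ into irreducible $K$-modules and to a Mackey decomposition, respectively. Then they are one layer apart.
\end{lem}

\begin{proof}
We have $\dim X=\dim\Hom_K(\Ind_A^K\eta,\Ind_B^K\tau)$. If both indices are at most $\mu$, then (F1) and the Cauchy--Schwarz inequality give $\dim X\leq\mu$. If one subgroup is normal of prime index and the other has index at most $\mu$, then one induced module is multiplicity-free and the other has at most $\mu$ irreducible summands. Again $\dim X\leq\mu$.

So assume that both are normal of prime index and that $\dim X>1$. Put $p=[K:B]$. The two induced modules share two nonisomorphic constituents. By (F2), these are $\sigma$ and $\sigma\otimes\lambda$ for a nontrivial character $\lambda$ of $K/B$, and both restrict to $\eta$. Hence $\eta\otimes\lambda\cong\eta$, and all $p$ summands $\sigma\otimes\lambda^j$ of $V$ restrict to $\eta$. Each of them contributes one line to $X$.

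Choose an invertible operator $J$ on $\eta$ with $Ja=\lambda(a)aJ$ for $a\in A$. Let $\Lambda$ act on the fiber $g\tau$ as the scalar $\lambda(g)$, so that $\Lambda g=\lambda(g)g\Lambda$ for $g\in K$. Then $Yf=\Lambda fJ^{-1}$ defines an invertible operator on $X$. The map $\Lambda$ carries the summand $\sigma\otimes\lambda^j$ to the summand $\sigma\otimes\lambda^{j-1}$, so $Y$ permutes the lines of the first basis cyclically.

Each $AW$ is spanned by subspaces of fibers, so it is preserved by $\Lambda$. It is multiplicity-free, since $A\cap B$ is normal of index $1$ or $p$ in $A$. Thus $\Hom_A(\eta,AW)$ is $Y$-invariant and has dimension at most $1$. Apply Lemma \ref{Shift}.
\end{proof}

\subsection{Two admissible chains}

We pass from one chain to another through their intersections, as in the Schreier refinement theorem.

\begin{thm}\label{Grid}
Let $V$ be an irreducible $K$-module. Any two bases of $V$ that are adapted to admissible chains of $K$ of length at most $\ell$ are $\ell^2+2\ell$ layers apart.
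\end{thm}

\begin{proof}
Appending trivial groups to a chain, with identity maps as edges, does not change an adapted basis. So let the chains be $(A_i)$ and $(B_j)$, both of length $\ell$. A lattice path from $(0,0)$ to $(\ell,\ell)$ with steps $(1,0)$ and $(0,1)$ gives an admissible chain of length $2\ell$, consisting of the groups $A_i\cap B_j$ along the path. The two extreme lattice paths give our two chains, followed by trivial groups.

One extreme is turned into the other by $\ell^2$ moves across a unit square. A move replaces $K'\geq A\geq C$ by $K'\geq B\geq C$, where
\[
K'=A_i\cap B_j,\quad A=A_{i+1}\cap B_j,\quad B=A_i\cap B_{j+1},\quad C=A\cap B.
\]
At each move, choose the modules for $B$ and the two adjacent levels of edges arbitrarily, and keep the rest of the branching system. Before and after the move, the basis vectors have the form $\pi f\pi'(1)$. Here $\pi:\sigma\to V$ is a composite of edges above $K'$, the map $\pi':\C\to\tau$ is a composite of edges below $C$, and $f$ is a composite of two edges. For fixed $\pi$ and $\pi'$, the old and new choices of $f$ form two bases of $\Hom_C(\tau,\sigma)$ as in Lemma \ref{ResSquare}. Each move therefore costs one layer.

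It remains to compare two bases adapted to the same chain of length $2\ell$. We may assume that they use the same modules, and we change the edges one level at a time. Each change is a direct sum of basis changes in spaces $\Hom(\tau,\sigma)$ for an admissible inclusion. These have dimension at most $\mu$ by (F1) and (F2). This costs $2\ell$ further layers.
\end{proof}

\section{An algorithm for the FFT on an arbitrary group}\label{FirstFFT}

Fix an admissible chain $G=G_0\geq\cdots\geq G_\ell=1$. Choose complete sets $\Y_i$ of irreducible $G_i$-modules for all $i\geq0$, and choose edges at all levels. Each module in each $\Y_i$ then has an adapted basis, which we call its \emph{standard basis}. The standard basis of $\rho\in\Y_{i-1}$ consists of the vectors $e(v)$, where $e:\sigma\to\rho$ is an edge and $v$ is a standard basis vector of $\sigma\in\Y_i$. We compute Fourier transforms in these bases.

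\subsection{Decomposing an induced module}

Let $H=G_1$ and choose a representative $t_x$ for each $x\in\Omega=G/H$. For $\sigma\in\Y_1$, the module $V=\C G\otimes_{\C H}\sigma$ has fibers $V_x=t_x\otimes\sigma$. Its \emph{coset basis} consists of the vectors $t_x\otimes v$ with $v$ standard. Each edge $e:\sigma\to\rho$ gives a $G$-map $\tilde e:V\to\rho$, with $\tilde e(g\otimes v)=ge(v)$. By Frobenius reciprocity, these maps together form an isomorphism
\[
\Phi_\sigma:V\longrightarrow\bigoplus_{\rho\in\Y_0}\ \bigoplus_{e:\sigma\to\rho}\rho .
\]

\begin{thm}[factorization theorem]\label{Factor}
With respect to the coset basis and the standard bases, $\Phi_\sigma$ is a product of at most $\ell^2+3\ell$ layers.
\end{thm}

\begin{proof}
Write $G_{j,x}$ for the stabilizer of $x$ in $G_j$. It is the intersection of $G_j$ with $t_xHt_x^{-1}$, so it is admissible in $G_j$, and the chain $(G_{j,x})_j$ is admissible.

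For each $j$ we construct a set $\Omega_j$ of representatives for the $G_j$-orbits on $\Omega$, and for each $x\in\Omega_j$ a branching system for $V_x$ along $G_{0,x}\geq\cdots\geq G_{j,x}$. Begin with $\Omega_0=\{H\}$. Given $x\in\Omega_j$, choose representatives $y=g_yx$, with $g_y\in G_j$, for the $G_{j+1}$-orbits in $G_jx$. These points make up $\Omega_{j+1}$. For $i\leq j$ the element $g_y$ lies in $G_i$, so it conjugates $G_{i,x}$ to $G_{i,y}$. Use $g_y$ to transport the branching system from $V_x$ to $V_y$, and extend it by one level to $G_{j+1,y}$.

Let $\W_j$ be the set of images of paths in the systems for all $x\in\Omega_j$. If $W\in\W_j$ lies in $V_x$, then $G_jW\cong\Ind_{G_{j,x}}^{G_j}W$. By construction,
\begin{equation}\label{Mackey}
V=\bigoplus_{W\in\W_j}G_jW,\qquad G_jW=\bigoplus_{W'}G_{j+1}W',
\end{equation}
where $W'$ runs over the members of $\W_{j+1}$ lying in one of the spaces $g_yW$. The second sum is a Mackey decomposition for $K=G_j$, $A=G_{j+1}$, and $B=G_{j,x}$.

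For each $W\in\W_j$ and $\eta\in\Y_j$, choose a basis of $\Hom_{G_j}(\eta,G_jW)$. Let $\B_j$ be the basis of $V$ consisting of the vectors $f(v)$, with $f$ one of the chosen maps and $v$ standard. For $j=0$ we choose the components of $\Phi_\sigma^{-1}$. For $j=\ell$ we choose the paths themselves.

We claim that $\B_j$ and $\B_{j+1}$ are one layer apart. Fix $W\in\W_j$, $\eta'\in\Y_{j+1}$, and a standard vector $v'\in\eta'$. In both bases, the vectors belonging to these data are the $f'(v')$, where $f'$ runs over a basis of $\Hom_{G_{j+1}}(\eta',G_jW)$. For $\B_j$, this basis consists of the composites $fe$ of a chosen map and an edge, so it is subordinate to a decomposition of $G_jW$ into irreducible $G_j$-modules. For $\B_{j+1}$, it is subordinate to the Mackey decomposition (\ref{Mackey}). The claim follows from Lemma \ref{IndSquare}.

Finally, $\Omega_\ell=\Omega$, and $\B_\ell\cap V_x$ is adapted to the chain $(G_{j,x})_j$. The part of the coset basis in $V_x$ is adapted to the chain $(t_xG_it_x^{-1})_{i\geq1}$. By Theorem \ref{Grid}, applied in all fibers at once, $\B_\ell$ and the coset basis are $\ell^2+2\ell$ layers apart.
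\end{proof}

\noindent{\bf Remark}: Double cosets and Mackey's theorem have been used in Fourier algorithms before; see \cite{MRDouble} and, for quantum circuits, \cite{Toolbox}. Maslen's algorithm for $S_n$ \cite{Maslen} also works by local changes to paths. The point here is that all the intersections of subgroups are controlled at once. We need no generators that commute with subgroups of the chain, and no branching rule.

\subsection{The recursion}

Write $f\in\C G$ as $\sum_xt_xf_x$ with $f_x\in\C H$, and suppose that the transforms of the $f_x$ are known. The column of $\hat f(\rho)$ indexed by the standard vector $e(v)$, where $e:\sigma\to\rho$, is
\[
f\cdot e(v)=\sum_xt_x\,e(f_xv)=\tilde e\Big(\sum_xt_x\otimes\hat f_x(\sigma)v\Big).
\]
The coordinates of the vector in parentheses are already known. So we obtain all of $\hat f$ by applying each $\Phi_\sigma$ to $d_\sigma$ vectors.

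Now use the same step on $G_1$, on $G_2$, and so on. The resulting algorithm has stages $i=\ell,\ldots,1$. Stage $i$ passes from $G_i$ to $G_{i-1}$ in $[G:G_{i-1}]$ independent instances. For each $\sigma\in\Y_i$, it applies one matrix $\Phi_\sigma$ of size $N_\sigma$ to $M_\sigma$ vectors, where
\begin{equation}\label{Counts}
N_\sigma=[G_{i-1}:G_i]d_\sigma,\qquad M_\sigma=[G:G_{i-1}]d_\sigma,\qquad\sum_{\sigma\in\Y_i}N_\sigma M_\sigma=|G|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{MuThm}]
By Theorem \ref{Factor}, (\ref{LayerCost}), and (\ref{Counts}), the algorithm uses $O(\ell^3(\mu+\log p_{\max})|G|)$ operations. For the first statement, use a refined composition series. For the second, use the chain of point stabilizers, with $\mu=n$, $\ell\leq n$, and $p_{\max}\leq n$.
\end{proof}

\section{Applying one matrix to many vectors}\label{Batch}

\begin{thm}\label{BatchThm}
Let $m,k\geq2$ be integers and let $M\geq m^{32k\log k}$. Any fixed complex $m\times m$ matrix can be applied to $M$ vectors with
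\[
O\big(k^8\log^3m\cdot m^{1+1/k}M\big)
\]
operations.
\end{thm}

This is a statement about rectangular matrix multiplication. Lotti and Romani \cite{LottiRomani} showed that for $M=m^a$ the cost is at most $m^{1+a+\delta(a)+o(1)}$, with $\delta(a)\to0$ as $a\to\infty$. Extending \cite{OpenAI}, Uzna\'nski \cite{Uznanski} and Amanov, van den Berg and Zuiddam \cite{ABZ} obtained $\delta(a)=1/(4a)$, which is better than the exponent in Theorem \ref{BatchThm}. Those results fix $a$ and leave a factor $m^{o(1)}$ unspecified. We need $a$ of order $\log m$ and a polylogarithmic factor, so we give a direct construction.

Two ideas in Lemma \ref{Convolution} come from \cite{OpenAI}, as presented in \cite{Uznanski}: cutting a convolution into polynomial products and their transposes, and separating the pieces by auxiliary coordinates. A constructive treatment of the square case is given in \cite{Pass}. Fixing a Hamming weight to avoid interpolation also appears in \cite{Lee}.

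\subsection{Reduction to polynomial products}

Fix $k\geq2$ and $n\geq1$. Let $P$ be the space of polynomials in $x_1,\ldots,x_n$ of degree less than $k$ in each variable, and $P^+$ the space of those of degree at most $k$ in each variable. Both carry their monomial bases. For $\alpha\in\{0,1\}^n$, let $Z_\alpha:P\to P^+$ be multiplication by $x^\alpha$.

\begin{lem}\label{Packing}
There are an integer $r\geq(1+1/k)^n$ and $2k\times r$ matrices $U_\alpha$ such that
\[
U=\sum_{\alpha\in\{0,1\}^n}U_\alpha\otimes Z_\alpha:\ \C^r\otimes P\longrightarrow\C^{2k}\otimes P^+
\]
has a left inverse $D$, where $D$ and $D^T$ each cost $O(nk^3(k+1)^n)$ operations.
\end{lem}

\begin{proof}
Let $b(x)$ be the $k\times(k+1)$ matrix of the map
\[
(z_0,\ldots,z_k)\longmapsto(z_0-xz_1,\ \ldots,\ z_{k-1}-xz_k).
\]
It is injective on vectors of polynomials of degree less than $k$. Indeed, a vector in the kernel has $z_i=x^{k-i}z_k$, and the case $i=0$ forces $z_k=0$.

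Put $r_0=2k$ and $r_j=r_{j-1}+\lfloor r_{j-1}/k\rfloor$. Then $r_j-k\geq(1+1/k)(r_{j-1}-k)$, so
\[
k(1+1/k)^j\leq r_j\leq2k(1+1/k)^j.
\]
Let $u_j(x_j)$ be the $r_{j-1}\times r_j$ block-diagonal matrix with $\lfloor r_{j-1}/k\rfloor$ blocks $b(x_j)$ and ones on the rest of the diagonal. Set $r=r_n$ and $\sum U_\alpha x^\alpha=u_1(x_1)\cdots u_n(x_n)$.

Let $V_j$ be the space of $r_j$-tuples of polynomials of degree less than $k$ in each of $x_1,\ldots,x_j$ and at most $k$ in each other variable. Then
\[
\dim V_j=r_jk^j(k+1)^{n-j}\leq2k(k+1)^n,
\]
and $U$ is the composite of the maps $u_j:V_j\to V_{j-1}$. Separate the blocks of $u_j$ and the monomials in the variables other than $x_j$. This exhibits $u_j$ as a direct sum of injections between spaces of dimension at most $k(k+1)$. So it has a left inverse with $O(k^3(k+1)^n)$ nonzero entries. Let $D$ be the composite of these $n$ left inverses.
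\end{proof}

For an $r\times r$ matrix $A$, define
\[
Q=\sum_{\alpha,\beta}U_\alpha AU_\beta^T\otimes Z_\alpha\otimes Z_\beta^T:\ \C^{2k}\otimes P\otimes P^+\longrightarrow\C^{2k}\otimes P^+\otimes P.
\]
Let a subscript in parentheses list the tensor factors on which a map acts. Then $Q=U_{(12)}(A\otimes I\otimes I)U_{(13)}^T$, and therefore
\begin{equation}\label{Recover}
A\otimes I_P\otimes I_P=D_{(12)}\,Q\,D_{(13)}^T.
\end{equation}
The left side applies $A$ to $k^{2n}$ vectors. On the right side, $Q$ is a $2k\times2k$ array of operators of the form
\[
T_\phi=\sum_{\alpha,\beta\in\{0,1\}^n}\phi(\alpha,\beta)\,Z_\alpha\otimes Z_\beta^T:\ P\otimes P^+\longrightarrow P^+\otimes P,
\]
with $\phi$ scalar-valued.

\subsection{Many polynomial products from one convolution}

Put $t=8k^2+1$ and $\Gamma=(\Z/(2k+1)\Z)^{2n}\times(\Z/t\Z)^{2n}$.

\begin{lem}\label{Convolution}
There is an integer $L$, depending only on $k$ and $n$, with
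\[
\frac{4^n(t-1)^{2n}}{(2n+1)nt}\leq L\leq\frac{|\Gamma|}{k^n(k+1)^n},
\]
such that any $T_\phi$ can be applied to $L$ vectors by one convolution on $\Gamma$ with a fixed function.
\end{lem}

\begin{proof}
Partition $\Z/(2k+1)\Z$ in two ways:
\begin{align*}
I_0&=\{0,\ldots,k-1\},& I_1&=\{k,\ldots,2k\},\\
J_0&=\{0,\ldots,k\},& J_1&=\{k+1,\ldots,2k\}.
\end{align*}
Identify each of these intervals, in order, with the monomials $1,x,x^2,\ldots$. Translation by $\xi\in\{0,1\}$ maps $I_0$ into $J_0$, where it acts as multiplication by $x^\xi$. It takes $k+a\in I_1$ to $k+1+b\in J_1$ exactly when $a=b+1-\xi$. So its component from $I_1$ to $J_1$ is the transpose of multiplication by $x^{1-\xi}$.

Call $w\in\{0,1\}^{2n}$ \emph{balanced} if it has exactly $n$ ones. For balanced $w$, put $I_w=\prod I_{w_i}$ and $J_w=\prod J_{w_i}$. By listing first the coordinates with $w_i=0$ and then those with $w_i=1$, we identify functions on $I_w$ with $P\otimes P^+$, and functions on $J_w$ with $P^+\otimes P$. For $\xi\in\{0,1\}^{2n}$, put
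\[
\phi_w(\xi)=\phi\big((\xi_i)_{w_i=0},\ (1-\xi_i)_{w_i=1}\big).
\]
Then the component from $I_w$ to $J_w$ of convolution with $\phi_w$ is $T_\phi$.

As $u$ ranges over $\{0,\ldots,t-2\}^{2n}$, the integer $\langle w,u\rangle$ takes at most $nt$ values. Let $E_w$ be a largest set on which it is constant. Let $L$ be the number of pairs $(w,u)$ with $w$ balanced and $u\in E_w$. The lower bound on $L$ follows from $\binom{2n}{n}\geq4^n/(2n+1)$. The upper bound holds because the sets $I_w\times\{u\}$ are disjoint in $\Gamma$.

Place the input vector labeled $(w,u)$ on $I_w\times\{u\}$, and put zeros on the rest of $\Gamma$. Convolve with the function whose value at $(\xi,g)$ is $\phi_g(\xi)$ for $\xi\in\{0,1\}^{2n}$ and $g$ balanced, and which vanishes elsewhere. Read the output labeled $(w',u')$ from $J_{w'}\times\{u'+w'\}$.

Suppose that input $(w,u)$ contributes to output $(w',u')$ through $(\xi,g)$. Since $I_0+\{0,1\}\subseteq J_0$, we have $w_i'=0$ whenever $w_i=0$. Both words are balanced, so $w'=w$. Next, $u+g\equiv u'+w\pmod t$. All coordinates of both sides lie between $0$ and $t-1$, so this is an equality of integer vectors. Taking the inner product with $w$ gives $\langle w,g\rangle=n$. Hence $g=w$ and $u=u'$. Each output is therefore $T_\phi$ applied to the input with the same label.
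\end{proof}

\subsection{Proof of Theorem \ref{BatchThm}}

Let $n$ be least with $(1+1/k)^n\geq m$. Then $(1+1/k)^n\leq2m$, and since $(1+1/k)^k\geq2$, we have $n\leq k\log m+1\leq2k\log m$. Pad the given matrix with zeros to an $r\times r$ matrix $A$, and carry out (\ref{Recover}) on $L$ inputs at once. This applies the matrix to $M_1=Lk^{2n}$ vectors. Since $(2k+1)t\leq k^8$,
\[
M_1\leq|\Gamma|\leq k^{16n}\leq m^{32k\log k}.
\]

The essential estimate is $(1+\frac1{2k})^2\leq(1+\frac1k)(1+\frac1{4k^2})$. With Lemma \ref{Convolution}, it gives
\begin{align*}
\frac{|\Gamma|}{M_1}&\leq(2n+1)nt\Big(1+\frac1{2k}\Big)^{2n}\Big(1+\frac1{8k^2}\Big)^{2n}\\
&\leq(2n+1)nt\Big(1+\frac1k\Big)^ne^{n/(2k^2)}=O\big(n^2k^2m^{1+1/k}\big).
\end{align*}
Applying $Q$ to $L$ vectors takes $4k^2$ convolutions on $\Gamma$, followed by the addition of their outputs. The cost is
\[
O(k^2|\Gamma|\log|\Gamma|)=O\big(n^3k^4\log k\cdot m^{1+1/k}M_1\big)=O\big(k^8\log^3m\cdot m^{1+1/k}M_1\big).
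\]
Each of $D$ and $D^T$ is applied $Lk^n$ times. By Lemma \ref{Packing}, this costs
\[
O\big(nk^3Lk^n(k+1)^n\big)=O(nk^3mM_1),
\]
which is within the same bound. Finally, $M\geq M_1$ vectors can be divided into at most $2M/M_1$ batches of size at most $M_1$. \qed

\section{A faster algorithm for the FFT}\label{SecondFFT}

Let $G$ be nonsolvable, and put $\mu=\mu(G)$ and $\nu=\nu(G)$. We run the algorithm of Section \ref{FirstFFT} on a refined composition series, and apply the small blocks by Theorem \ref{BatchThm} whenever $M_\sigma$ is large enough. We first show that the remaining $\sigma$ carry little of the data.

\subsection{Most blocks are repeated many times}

Let $\cp(G)$ be the number of irreducible representations of $G$ divided by $|G|$. This is also the proportion of pairs in $G\times G$ that commute, so $\cp(H)\leq[G:H]^2\cp(G)$ for $H\leq G$. Guralnick and Robinson \cite{GR} proved that every finite group $K$ satisfies $\cp(K)\leq[K:F(K)]^{-1/2}$, where $F(K)$ is the Fitting subgroup. Since $F(K)$ is solvable, it follows that
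\begin{equation}\label{Commuting}
\cp(K)\leq\nu(K)^{-1/2}.
\end{equation}

\begin{lem}\label{Scarce}
For every stage $i$ and every $M_0>0$,
\[
\sum_{\sigma\in\Y_i:\ M_\sigma<M_0}N_\sigma M_\sigma\leq\mu^2M_0^2\,\nu^{-1/2}|G|.
\]
\end{lem}

\begin{proof}
By (\ref{Counts}), each term equals $[G:G_i]d_\sigma^2$, with $d_\sigma<M_0/[G:G_{i-1}]$. There are at most $\cp(G_i)|G_i|$ terms. So the sum is at most
\[
M_0^2|G|\,\frac{\cp(G_i)}{[G:G_{i-1}]^2}.
\]
If $[G_{i-1}:G_i]\leq\mu$, the fraction is at most $\mu^2\cp(G)\leq\mu^2\nu^{-1/2}$. Otherwise $G_{i-1}/G_i$ is an abelian factor of the original composition series. Then $\nu\leq[G:G_{i-1}]\,\nu(G_i)$, and (\ref{Commuting}) for $G_i$ shows that the fraction is at most $\nu^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NuThm}]
We have $h\geq1$, by Cayley's theorem. If $h<262$, the exponent of $\mu$ in the statement is at least $1$, and Theorem \ref{MuThm} suffices. Otherwise, let $k\geq2$ be the largest integer with $131k\log k\leq h$, and put $M_0=\mu^{32k\log k}$. Since $6+128k\log k\leq h$, we have $\mu^3M_0^2\leq\nu^{1/2}$.

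Consider one stage. By Lemma \ref{Scarce}, the $\sigma$ with $M_\sigma<M_0$ account for at most $|G|/\mu$ coordinates. We apply their layers directly. By (\ref{LayerCost}) and Theorem \ref{Factor}, this costs $O(\ell^2|G|\log|G|)$ operations.

For any other $\sigma$, we apply the layers of $\Phi_\sigma$ in turn to all $M_\sigma$ vectors together. Fourier blocks and blocks of size $1$ cost $O(\log|G|)$ per coordinate. A block of size $m$, with $2\leq m\leq\mu$, acts on $M_\sigma\geq m^{32k\log k}$ vectors. By Theorem \ref{BatchThm}, its cost per coordinate is
\[
O(k^8\log^3\mu\cdot\mu^{1/k})=O(\mu^{1/k}\log^8|G|),
\]
because $k\log\mu\leq\log\nu\leq\log|G|$.

There are $\ell\leq\log|G|$ stages, each with $O(\ell^2)$ layers. By (\ref{Counts}), the total cost is $O(\mu^{1/k}|G|\log^{11}|G|)$. Finally, the maximality of $k$ gives
\[
h<131(k+1)\log(k+1)\leq262\,k\log(2h),
\]
so $1/k\leq262\log(2h)/h$.
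\end{proof}

\subsection{Proof of Theorem \ref{Main}}

If $G$ is solvable, then $\mu=2$ and Theorem \ref{MuThm} applies. Otherwise let $T$ be a nonabelian composition factor whose least faithful permutation degree is $\mu$. If $T$ is sporadic, then $\mu$ is bounded. If $T=A_n$, then $\mu\leq n\leq\log|G|$. In both cases Theorem \ref{MuThm} gives $\Cx(G)=O(|G|\log^4|G|)$.

By the classification of finite simple groups, we may now assume that $T={}^dX_r(q)$, where $X_r$ is a root system of rank $r$ and $q\leq q(G)$. We use two crude bounds:
\[
\mu\leq q^{31r},\qquad|T|\geq q^{r^2/4}.
\]
For the first, a classical group acts faithfully on the points of its natural projective space, and an exceptional group has order at most $q^{31r}$. For the second, $X_r$ has at least $r^2/2$ positive roots, and if it has $a$ of them, then a Sylow subgroup of $T$ in the defining characteristic has order at least $q^{a/2}$. See \cite{Carter} for the group orders.

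It follows that $h\geq\log|T|/\log\mu\geq r/124$. The function $\log(2h)/h$ is bounded for $h\geq1$ and decreasing for $h\geq2$. Hence $\log(2h)/h=O(\log(2r)/r)$, and
\[
\mu^{262\log(2h)/h}\leq q^{O(\log(2r))}=(2r)^{O(\log q)}.
\]
Since $|G|\geq60$, we have $2r\leq4\sqrt{\log|G|}\leq\log^2|G|$. The theorem now follows from Theorem \ref{NuThm}. \qed

\bigskip\noindent{\bf Remark}: Theorem \ref{NuThm} also covers some groups of unbounded field size. If $\log\nu\geq\log^2\mu$, then $h\geq\log\mu$, and the power of $\mu$ is at most $(2h)^{262}$. All such groups satisfy the conjectured bound with absolute constants.

\section{FFTs on inverse semigroups}\label{Semigroups}

Let $S$ be an inverse semigroup of order $N$. Write $\dom(s)=s^{-1}s$. The natural partial order is given by $s\leq t$ if and only if $s=t\dom(s)$. For each idempotent $e\leq\dom(t)$, exactly one element below $t$ has domain $e$, namely $te$. The \emph{groupoid basis} $\{\s\}$ of $\C S$ is defined by $t=\sum_{s\leq t}\s$.

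\subsection{From the $\{\s\}$ basis to a Fourier basis}

Steinberg \cite{Steinberg} gives an isomorphism $\C S\cong\bigoplus_jM_{m_j}(\C G_j)$ that carries the groupoid basis to the elements $gE_{a,b}$. Here $j$ runs over the $\mathcal D$-classes of $S$, $m_j$ is the number of idempotents in the class, and $G_j$ is a maximal subgroup in it. As observed in \cite{Rook,Malandro}, the complexity $\Cx^{\s}(S)$ of the Fourier transform from the groupoid basis is therefore at most $\sum_jm_j^2\,\Cx(G_j)$. Since $\sum_jm_j^2|G_j|=N$, Theorems \ref{Main} and \ref{MuThm} give the following.

\begin{cor}
If all maximal subgroups of $S$ have field size at most $q$, then $\Cx^{\s}(S)\leq c_1|S|(\log|S|)^{c_2\log q}$. Every inverse subsemigroup $S$ of the rook monoid $R_n$ satisfies $\Cx^{\s}(S)=O(n^4|S|)$.
\end{cor}

\subsection{From the $\{s\}$ basis to a Fourier basis}

Every group satisfies $\Cx(G)=O(|G|^{3/2})$ by \cite{Umans}, so $\Cx^{\s}(S)=O(N^{3/2})$. What remains is the change to the groupoid basis, which is the zeta transform
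\[
f_\zeta(s)=\sum_{t\geq s}f(t).
\]
Earlier algorithms for it are fast when there are few irreducible elements \cite{Zeta,MalandroInv}. We use instead the block decomposition that Munro, Sandlund and Sinnamon \cite{MSS} introduced for storing lattices, together with the following lemma.

\begin{lem}\label{CosetSums}
Suppose that $\phi\in\C G$ and its Fourier transform are known, and let $K\leq G$ have index $i$. The sums of $\phi$ over the left cosets of $K$ can be computed in $O(i\sqrt{|G|})$ operations.
\end{lem}

\begin{proof}
If $i\geq\sqrt{|G|}$, add directly. Otherwise, note that the sums are the coordinates of $\phi\cdot K$ in the permutation module $\C[G/K]$. In a suitable basis of this module, $\phi$ acts by a direct sum of the known matrices $\hat\phi(\rho)$. Applying this matrix to the fixed vector $K$, and returning to the basis of cosets, takes at most $2i^2$ operations.
\end{proof}

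\begin{proof}[Proof of the upper bound in Theorem \ref{SemiThm}]
Partition the idempotents as follows. As long as some remaining idempotent has at least $\sqrt N$ remaining idempotents below or equal to it, choose a minimal such $e$, and remove the block $B_e$ of all remaining $e'\leq e$. This produces at most $\sqrt N$ blocks and a leftover set $B_*$. The set of remaining idempotents is upward closed at every step. In particular, if $e'\in B_e$ and $e'\leq e''\leq e$, then $e''\in B_e$.

If $\dom(s)\in B_*$ and $t\geq s$, then $\dom(t)\in B_*$. So each $t$ lies above fewer than $\sqrt N$ such elements $s$, and all their values $f_\zeta(s)$ cost at most $N^{3/2}$ operations.

For each block $B_e$, compute $f_e(u)=\sum_{t:\,te=u}f(t)$. This costs $N$ operations per block. If $\dom(s)\in B_e$, then $s\leq t$ is equivalent to $s\leq te$, so
\[
f_\zeta(s)=\sum_{u\geq s,\ \dom(u)\in B_e}f_e(u).
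\]
By the minimality of $e$, each $u$ with $\dom(u)\in B_e\setminus\{e\}$ occurs in fewer than $\sqrt N$ of these sums. Such terms cost at most $N^{3/2}$ operations over all blocks.

It remains to add the terms with $u\in L_e$, where $L_e=\{u:\dom(u)=e\}$. The maximal subgroup $G_e$ at $e$ acts freely on $L_e$ on the right. The number $m$ of orbits is the number of idempotents in the $\mathcal D$-class of $e$, so $m^2|G_e|\leq N$. For each orbit $aG_e$, compute the Fourier transform of $g\mapsto f_e(ag)$.

For $e'\in B_e$, the value $f_e(ag)$ must be added to $f_\zeta(age')$. The element $age'$ depends only on the coset $gK$, where $K=\{g\in G_e:ge'=e'\}$. Distinct cosets give distinct elements $ge'\in L_{e'}$, so $[G_e:K]\leq|L_{e'}|$. By Lemma \ref{CosetSums}, computing these coset sums and adding them to their destinations costs, for the whole block,
\[
O\Big(m|G_e|^{3/2}+m\sqrt{|G_e|}\sum_{e'\in B_e}|L_{e'}|\Big)=O\Big(\sqrt N\sum_{e'\in B_e}|L_{e'}|\Big).
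\]
The sets $L_{e'}$ partition $S$, so the total over all blocks is $O(N^{3/2})$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{SemiThm}]
We use the standard construction of many lattices from a finite plane; compare \cite{KlotzLucht}. For a prime $p$, there are $p^3$ incidences between the points and the nonvertical lines of $\F_p^2$. Choose any set $I$ of incidences. Order the points and lines by $I$, and adjoin a least element. Two lines have at most one common point, so this is a meet-semilattice. It is thus a commutative inverse semigroup $S_I$ of order $N=2p^2+1$.

The irreducible representations of $S_I$ are the $N$ characters $\chi_s$, where $\chi_s(t)$ is $1$ if $s\leq t$ and $0$ otherwise. So there is only one Fourier transform, and the positions of the zeros in its matrix $(\chi_s(t))$ determine $I$.

Suppose that all $2^{p^3}$ of these matrices can be computed with $T$ operations, where $N\leq T\leq N^2$. There are at most $(N+T+1)^{2T+N}$ ways to choose the operands and the outputs of a program. For each choice, the $N^2$ entries of the computed matrix are polynomials of degree at most $T$ in the $T$ constants. By \cite{RBG}, a list of $a$ polynomials of degree at most $d$ in $v$ variables has at most $\binom{ad+v}{v}$ zero patterns. Hence
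\[
2^{p^3}\leq(N+T+1)^{2T+N}\binom{N^2T+T}{T}\leq N^{O(T)},
\]
and $T=\Omega(N^{3/2}/\log N)$.
\end{proof}

\begin{center}
{\bf Concluding remarks}
\end{center}

By Theorem \ref{Main}, a sequence of groups can fail to have quasilinear Fourier transforms only if it involves simple groups of Lie type over larger and larger fields. Our method does not reach a family such as $E_8(q)$ with $q\to\infty$. There the blocks have size $q^{O(1)}$ and are repeated only $q^{O(1)}$ times, which is too few for Theorem \ref{BatchThm} to give a polylogarithmic cost per entry. We expect that the rest of the conjecture will require information about the entries of these blocks.

We have not tried to optimize any exponent. Theorem \ref{BatchThm} is of theoretical interest only, but the algorithm of Section \ref{FirstFFT} uses just small dense matrices and cyclic FFTs. It would be worthwhile to learn how quickly its constants can be computed from generators of a permutation group.

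\end{document}
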